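\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dtv}{\mathrm{dist}_{\mathrm{TV}}}
\newcommand{\poly}{\mathrm{poly}}
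\newcommand{\bern}{\mathrm{Bern}}
\newcommand{\Unif}{\mathrm{Unif}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\rej}{rej}

\title{Identity Testing Against Bounded Distinguishers\\ Is Complete for Testable Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An identity tester against a class $\cF$ must accept a reference distribution $Q$ and reject every distribution that some $f\in\cF$ tells apart from $Q$. Bun, Desai and Ferreira Pinto Jr.~\cite{BDF26} showed that testable learners yield such testers, and asked which pairs $(Q,\cF)$ have computationally efficient ones. We prove that, for every samplable $Q$, these are exactly the pairs that are testably learnable. A tester with $m$ samples yields a testable agnostic learner with $O(m^2+\eps^{-4})$ samples, at the cost of a $\poly(m/\eps)$ factor in time. The quadratic dependence on $m$ is optimal.

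The proof shows that data can be \emph{repaired}. Given black-box access to any test that accepts $Q$, one can efficiently learn which points to delete and which to add so that the test accepts, while moving barely more mass than the total variation distance to $Q$. The consequences include:
\begin{enumerate}
\item Every tester-learner for a samplable marginal can be made tolerant.
\item For diffuse marginals, membership queries give no superpolynomial advantage in testable learning, proper or improper. In particular, halfspaces and decision trees have testable proper learners with error $\opt+\eps$ that use only samples.
\item Testable PAC verification has essentially the same sample complexity as identity testing, and efficient testers give doubly efficient one-message protocols.
\item An identity tester suffices for learning under arbitrary covariate shift and under nasty noise.
\end{enumerate}
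\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Efficient agnostic learning algorithms usually assume that the unlabeled data follow a particular distribution $Q$, such as the standard Gaussian. In high dimension, this assumption cannot be checked in total variation (TV) distance with a feasible number of samples. Several models therefore ask the learner to protect itself by other means. A testable learner may reject a suspicious data set \cite{RV23}. A tolerant learner must also accept data that are only slightly off \cite{GSSV24}. A learner facing covariate shift may abstain on individual points \cite{GKKM20}, and one facing nasty noise must survive an adversary who edits the sample \cite{BEK02}.

The general-purpose algorithms in these models rest on an analytic hypothesis, that the concept class is approximated or sandwiched by low-degree polynomials, and each model has needed its own argument. Bun, Desai and Ferreira Pinto Jr.~\cite{BDF26} isolated a task that involves neither polynomials nor labels. For a family $\cF$ of functions $\cX\to\bits$, the \emph{fooling distance} is
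\[
\dist_\cF(P,Q):=\sup_{f\in\cF}\bigl|\E_P[f]-\E_Q[f]\bigr|.
\]

\begin{definition}[$\cF$-identity testing \cite{BDF26}]
An \emph{$\eps$-identity tester to $Q$ against $\cF$} draws samples from an unknown $P$ and, with probability at least $1-\delta$, behaves as follows.
\begin{itemize}
\item \textbf{(Completeness)} It accepts when $P=Q$.
\item \textbf{(Soundness)} It rejects when $\dist_\cF(P,Q)>\eps$.
\end{itemize}
\end{definition}

They proved that a testable learner yields such a tester. Their partial converse needs membership queries and a separate agnostic learner, and they left open a characterization of the pairs $(Q,\cF)$ with efficient testers. A tester does look much weaker than the learners above.

\begin{example}\label{ex:collision}
Let $Q$ be uniform on $[k]$, let $\cF$ contain all Boolean functions, and let $\eps$ be a constant. Counting collisions among $O(\sqrt k)$ samples gives an identity tester (see \cite{Pan08}). This tester sees too little of the domain to learn a labeling. It never exhibits a distinguisher, and it rejects if one percent of the mass is moved to a single point.
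\end{example}

In this paper we show that the one bit returned by an arbitrary identity tester is nevertheless enough for all of these tasks. All our reductions are uniform and black-box. We summarize the results here.

\begin{enumerate}
\item \textbf{Repairing a distribution} (Section~\ref{sec:intro-repair}). Any data distribution can be efficiently edited so that it passes a given $m$-sample test for $Q$. Learning the edit takes $O(m^2+\eps^{-4})$ samples.
\item \textbf{Testable learning} (Section~\ref{sec:intro-tl}). Identity testing, testable learning, tolerant testable learning and testable learning with queries are polynomially equivalent. This answers the question of \cite{BDF26}.
\item \textbf{PAC verification} (Section~\ref{sec:intro-ver}). Testable verification joins the equivalence, and the verifier needs no more samples than the tester, up to constants and an additive $O(\eps^{-2})$.
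\item \textbf{Distribution shift and contamination} (Section~\ref{sec:intro-shift}). Guarantees previously derived from polynomial approximations hold for every class with an identity tester.
\end{enumerate}

Throughout, $t_Q$ is the time needed to sample from $Q$. When an algorithm with $m$ samples and running time $t$ is given, we abbreviate
\[
\bar m:=m+\eps^{-2},\qquad \bar t:=\poly(\bar m)\cdot(t+t_Q).
\]

\subsection{Repairing a distribution}\label{sec:intro-repair}

Our main technical result does not mention $\cF$.

\begin{theorem}[Repair; informal]\label{thm:intro-repair}
Let $\cL$ be any algorithm that reads $m$ labeled examples, runs in time $t$, and accepts with high probability whenever their marginal is $Q$. Let $\cD$ be an arbitrary labeled distribution, with marginal $P$. Using $O(\bar m^2)$ samples from $\cD$ and time $\bar t$, one can learn a procedure that turns samples from $\cD$ into samples from a distribution $\tilde\cD$ such that, with high probability,
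\[
\dtv(\tilde\cD,\cD)\le\dtv(P,Q)+2\eps\qquad\text{and}\qquad \cL\text{ accepts }\tilde\cD .
\]
\end{theorem}

If the density ratio of $Q$ to $P$ were known, we would thin the data where $P$ exceeds $Q$ and add points from $Q$ elsewhere. That ratio cannot be learned. We instead maintain a guess for it, together with a guess for the conditional law of the labels. The guesses describe an ideal world that we can simulate and in which $\cL$ accepts. If $\cL$ rejects in the real world, a hybrid argument shows how to improve one of the guesses.

The usual hybrid argument gives a bounded distinguisher with advantage about $1/m$. Boosting it takes $m^2$ rounds of $m$ samples each. We apply the hybrid argument to a strictly concave function of the conditional rejection probability. The curvature pays for the variance of the distinguisher in both worlds, so we can take steps of constant size and finish in $O(m)$ rounds.

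\subsection{Testable learning}\label{sec:intro-tl}

Let $\err(h,\cD)$ be the probability that $h(x)\ne y$ for $(x,y)\sim\cD$, and let $\opt(\cF,\cD):=\inf_{f\in\cF}\err(f,\cD)$.

\begin{definition}[Testable learning \cite{RV23,GSSV24}]
An \emph{$\eta$-tolerant $\eps$-testable learner} for $\cF$ with respect to $Q$ draws samples from an arbitrary $\cD$, with marginal $P$, and either rejects or outputs $h:\cX\to\bits$. With probability at least $1-\delta$:
\begin{itemize}
\item \textbf{(Completeness)} It does not reject when $\dtv(P,Q)\le\eta$.
\item \textbf{(Soundness)} Any output satisfies $\err(h,\cD)\le\opt(\cF,\cD)+\eta+\eps$.
\end{itemize}
The case $\eta=0$ is ordinary testable learning. The learner is \emph{proper} if $h\in\cF$, and \emph{$\beta$-semiagnostic} if $\opt$ is replaced by $\beta\cdot\opt$. For a \emph{query} learner, the labels are a function of $x$ that the learner may evaluate anywhere.
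\end{definition}

\paragraph*{Identity testing implies testable learning.}

\begin{theorem}[Main theorem]\label{thm:main}
Suppose there is an $\eps$-identity tester to $Q$ against $\cF$ with $m$ samples and time $t$. Then for every $\eta\ge0$ there is an $\eta$-tolerant $10\eps$-testable learner for $\cF$ with respect to $Q$ with $O(\bar m^2)$ samples and time $\bar t$.
\end{theorem}

Example~\ref{ex:collision} shows that the exponent $2$ cannot be lowered (Remark~\ref{rem:tight}). The proof gives a learner that never needs to reject. It abstains on a $\dtv(P,Q)+O(\eps)$ fraction of the points and competes with $\cF$ on the rest. Given a tester with accuracy $\eps/B$, it also learns agnostically under every unknown marginal $P\le B\cdot Q$.

\paragraph*{Every tester-learner can be made tolerant.}
Theorem~\ref{thm:intro-repair} applies directly to learners with weaker guarantees, which need not imply identity testers. For instance, it turns the polynomial-time tester-learner of \cite{DKKLZ23} for origin-centered halfspaces under the Gaussian into one that accepts every marginal within TV distance $\eta$ and has error $O(\opt+\eta)+\eps$.

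\paragraph*{Queries are unnecessary.}
Lange and Qiao \cite{LQ26} showed that a testable query learner yields a sample-based agnostic learner under $Q$. We show that it yields a sample-based \emph{testable} learner, as long as $Q$ can be cut into cells of polynomially small mass. Properness is preserved as well. In \cite{BDF26}, proper learners for halfspaces and decision trees either use queries or have error $3\cdot\opt+\eps$, and the authors ask whether the queries are needed. They are not.

\begin{theorem}\label{thm:intro-proper}
The following classes have tolerant $\eps$-testable proper learners that use only samples:
\begin{enumerate}
\item halfspaces over $\R^n$ with respect to the standard Gaussian, in time $n^{\tilde O(1/\eps^2)}+(1/\eps)^{O(1/\eps^6)}$;
\item size-$s$ decision trees with respect to $\Unif(\bits^n)$, in time $(n/\eps)^{O(\log(s/\eps))}$.
\end{enumerate}
\end{theorem}

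\paragraph*{Connection to refutation.}
It was suggested in \cite{BDF26} that a characterization might come from refutation complexity \cite{Vad17,KL18}. Theorem~\ref{thm:refutation} gives one for an arbitrary family of marginals, with no sampler. It also lowers the sample overhead in the reduction of Kothari and Livni \cite{KL18} from cubic to quadratic in $m$.

\subsection{PAC verification}\label{sec:intro-ver}

\begin{definition}[Testable verification \cite{GRSY21,BDF26}]
A verifier with samples from $\cD$ interacts with a prover and then rejects or outputs $h$. The protocol \emph{testably verifies $\cF$ to error $\eps$} with respect to $Q$ if, with probability at least $1-\delta$:
\begin{itemize}
\item \textbf{(Completeness)} The verifier does not reject when $\cD$ has marginal $Q$ and the prover is honest. The honest prover has its own samples from $\cD$.
\item \textbf{(Soundness)} For every $\cD$ and every prover, any output satisfies $\err(h,\cD)\le\opt(\cF,\cD)+\eps$.
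\end{itemize}
The protocol is \emph{proper} if $h\in\cF$.
\end{definition}

The protocols of \cite{BDF26} start from a tester that works for \emph{all} reference distributions. Their prover knows $\cD$ exactly, and their time and communication are not bounded. For testable verification, a tester for $Q$ alone gives an efficient protocol.

\begin{theorem}\label{thm:verification}
An $\eps$-identity tester with $m$ samples and time $t$ yields a one-message protocol that testably verifies $\cF$ to error $O(\eps)$. The verifier uses $O(\bar m)$ samples, the prover uses $O(\bar m^2)$ samples, and both run in time $\bar t$. With unrestricted verifier time, the protocol can be made proper.

Conversely, a protocol with error $\eps/8$ and $m_V$ verifier samples yields an $\eps$-identity tester with $m_V+O(\eps^{-2})$ samples, whose time is polynomial in $1/\eps$, $t_Q$ and the time of the two parties.
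\end{theorem}

Together, these results give the following characterization.

\begin{corollary}[Equivalence]\label{cor:equivalence}
Fix $Q$ and $\cF$. If one of the following tasks can be solved with accuracy $\eps$ in time $t$, then all can be solved with accuracy $O(\eps)$ in time $\poly(t,t_Q,1/\eps)$: identity testing, testable learning, $\eta$-tolerant testable learning for all $\eta$, and testable verification (counting the time of both parties). If $Q$ is $1/\poly(t/\eps)$-diffuse (Definition~\ref{def:diffuse}), testable query learning may be added to the list.
\end{corollary}

\subsection{Distribution shift and contamination}\label{sec:intro-shift}

Testable learning with distribution shift (TDS learning) \cite{KSV24} and PQ learning \cite{GKKM20} ask for predictions on an arbitrary test marginal, given labels only under $Q$. The first model may reject the test set, and the second may only abstain on individual points. Theorem~\ref{thm:shift} derives both from an identity tester. Theorem~\ref{thm:nasty} does the same for nasty noise of rate $\eta$, with error $\opt+2\eta+\eps$. For PQ learning and nasty noise, the tester is run with accuracy $\Theta(\eps^2)$.

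\subsection{Discussion}

\paragraph*{Boosting and simulators.}
Extracting a predictor from a distinguisher by a hybrid argument is due to Yao \cite{Yao82}. Vadhan \cite{Vad17} and Kothari and Livni \cite{KL18} combined it with boosting to turn refuters into learners, and that is the starting point of our label update. Learning a simulator by descending along distinguishers underlies the regularity lemma of \cite{TTV09}, its uniform version \cite{VZ13}, multicalibration \cite{HKRR18}, and its analogue for importance weights \cite{GRSW22}. Our audits see the model's values on their sample, like the sample-access distinguishers of \cite{DKRRY21}. That a calibrated, multiaccurate simulator gives a near-optimal classifier is from \cite{GHKRW23}. A non-uniform Hellinger-type account of multi-sample indistinguishability appears in \cite{MPV25}. What we add is the joint repair of marginal and labels at nearly minimal cost, its certification by an identity tester, and the quadratic sample bound.

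\paragraph*{Filtering and correction.}
Deleting points until low-degree polynomials behave as they do under $Q$ is the method of \cite{GSSV24,KSTV25,CGKSV26}. See \cite{CKKSV24} for TDS learning and \cite{KSV26} for an overview. Theorem~\ref{thm:intro-repair} is a filter for an arbitrary test. It can also be viewed as a computational analogue of sampling correctors \cite{CGR18}. Black-box equivalences involving PQ learning are known in the distribution-free setting \cite{KK21,KPSV26}, whereas our hypothesis concerns a single distribution. Identity testers against fooling distance are also used for property testing in \cite{CFHS26}.

\paragraph*{Future work.}
Our characterization is an equivalence between tasks, in the sense of \cite{Vad17,KL18}, and does not supply a combinatorial parameter. We have not optimized the polynomial in $\bar t$. Finally, repairing the marginal uses a sampler for $Q$, and we do not know which families of marginals admit a black-box tolerance theorem.

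\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes conventions and Section~\ref{sec:repair} proves the repair theorem. Sections~\ref{sec:tl}, \ref{sec:ver} and~\ref{sec:shift} apply it to testable learning, verification, and shifted or contaminated data.

\section{Preliminaries}\label{sec:prelim}

As in \cite{BDF26}, $\cF$ is closed under complementation. We take $\eps\le1/2$, and $\delta$ is a sufficiently small constant on which sample and time bounds may depend. Algorithms that we assume fail with probability at most $\delta$, and those we construct fail with probability $O(\delta)$. The error of an identity tester can be reduced by majority vote, so any constant confidence is attainable in Corollary~\ref{cor:equivalence}.

All functions are measurable. Arithmetic, exponentials and uniform draws from $[0,1]$ have unit cost. Time bounds hold on all inputs, and they also bound the time to evaluate any function that the algorithm outputs.

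We allow \emph{subprobability} measures. A draw from one returns the symbol $\bot$ with the missing probability. For any measure $\mu$, the notation $\E_\mu[F]$ means $\int F\,d\mu$, and $F\mu$ is the measure with density $F$ with respect to $\mu$. For $g:\cX\to[0,1]$, we write $Q_g$ for the law of $(x,y)$ with $x\sim Q$ and $y\sim\bern(g(x))$. Thus $Q_{1/2}$ has uniformly random labels.

Following \cite{BDF26}, let $\mathrm{Mix}(P,Q)$ draw a uniform label $y$, and then $x\sim P$ if $y=1$ and $x\sim Q$ if $y=0$. Then $\mathrm{Mix}(Q,Q)=Q_{1/2}$. The error of $f$ on $\mathrm{Mix}(P,Q)$ is $\frac12(1-\E_P[f]+\E_Q[f])$, so
\begin{equation}\label{eq:mix}
\opt(\cF,\mathrm{Mix}(P,Q))=\tfrac12-\tfrac12\dist_\cF(P,Q).
\end{equation}

The next condition is used only in the results about membership queries.

\begin{definition}\label{def:diffuse}
$Q$ is \emph{$\tau$-diffuse} if $\cX$ has a partition into countably many cells of $Q$-mass at most $\tau$, such that the cell of a point can be computed in time $O(t_Q)$.
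\end{definition}

\section{Repairing a Distribution Against an Audit}\label{sec:repair}

In this section $\cD$ is an arbitrary subprobability measure on $\cX\times\bits$, with marginal $P$.

\subsection{Models and audits}

\begin{definition}[Model]
A \emph{model} is a pair $M=(\phi,\psi)$ of bounded functions $\cX\to\R$. It determines
\[
w:=\min\{1,e^{\phi}\},\qquad u:=\min\{1,e^{-\phi}\},\qquad g:=\frac{e^\psi}{1+e^\psi}.
\]
A \emph{real record} is a draw from $\frac12w\cD$, and an \emph{ideal record} is a draw from $\frac12uQ_g$.
\end{definition}

A real record is obtained by drawing $(x,y)$ from $\cD$ and keeping it with probability $w(x)/2$. Ideal records need no access to $\cD$. One should think of $e^\phi$ as a guess for $dQ/dP$ and of $g(x)$ as a guess for $\Pr[y=1\mid x]$. If both guesses are right, real and ideal records have the same law.

\begin{definition}[Audit]
An \emph{audit of size $N$} is a randomized algorithm that reads $N$ independent records and $N$ independent \emph{reference points} drawn from $Q$, and then accepts or rejects. Each point $x$ that it reads is annotated with $(\phi(x),\psi(x))$, and it has no other access to $M$. The audit is \emph{$\alpha$-valid} if, for every model, it rejects ideal records with probability at most $\alpha$. We write $\rej(M)$ for the probability that it rejects real records.
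\end{definition}

\begin{theorem}[Repair]\label{thm:repair}
Given an $\alpha$-valid audit of size $N$ that runs in time $t$, one can find a random model $M$ with
\[
\E[\rej(M)]\le4\alpha,
\]
using $O(N^2/\alpha)$ draws from $\cD$ and time $\poly(N/\alpha)\cdot(t+t_Q)$.
\end{theorem}

Before proving the theorem, we set up the hybrid argument and analyze a single update.

\subsection{A hybrid argument that controls variance}

Fix a model. We describe $N$ records by $2N$ items $\xi_1,\dots,\xi_{2N}$. The first $N$ are the \emph{locations}, in $\cX\cup\{\bot\}$, and the last $N$ are the labels. The location $\bot$ has a fixed dummy label.

Let $V_j(\xi_1,\dots,\xi_j)$ be the probability that the audit rejects when the remaining items are generated by the ideal rules. That is, missing locations are drawn from $\frac12uQ$, a missing label at location $x$ is drawn from $\bern(g(x))$, and the reference points and coins are fresh. This defines $V_j$ on every prefix, including those of ideal probability zero. Note that $V_{j-1}$ is the average of $V_j$ over an ideal choice of $\xi_j$.

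Let $\sigma(v):=2v-v^2$, and let $G_j$ be the expectation of $\sigma(V_j)-\sigma(V_{j-1})$ over \emph{real} records. We have $V_0\le\alpha$, the real expectation of $V_{2N}$ is $\rej(M)$, and $v\le\sigma(v)\le2v$ on $[0,1]$. Telescoping gives
\begin{equation}\label{eq:telescope}
\sum_{j=1}^{2N}G_j\ge\rej(M)-2\alpha .
\end{equation}
Our distinguishers are built from the following function on $[0,1]^2$:
\begin{equation}\label{eq:theta}
\Theta(a,b):=\sigma(b)-\sigma(a)+\tfrac12(b-a)^2=2(1-a)(b-a)-\tfrac12(b-a)^2 .
\end{equation}

\begin{lemma}\label{lem:variance}
Let $\mu,\nu$ be probability measures on a common space, and let $b$ be a $[0,1]$-valued function on it. Put $a:=\E_\nu[b]$, $\theta:=\Theta(a,b)$ and $S:=\E_\mu[\theta^2]+\E_\nu[\theta^2]$. Then $|\theta|\le2$ and
\[
\E_\mu[\theta]-\E_\nu[\theta]\ge\E_\mu[\sigma(b)-\sigma(a)]+S/8 .
\]
\end{lemma}
\begin{proof}
Use the first expression in \eqref{eq:theta} under $\mu$ and the second under $\nu$. Since $\E_\nu[b-a]=0$,
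\[
\E_\mu[\theta]-\E_\nu[\theta]=\E_\mu[\sigma(b)-\sigma(a)]+\tfrac12\E_\mu[(b-a)^2]+\tfrac12\E_\nu[(b-a)^2].
\]
Also $\theta=(b-a)(2-\frac32a-\frac12b)$, so $|\theta|\le2|b-a|$.
\end{proof}

\subsection{Improving the model}

Let $W(z):=e^z$ for $z\le0$ and $W(z):=1+z$ for $z\ge0$, so that $W'(\phi)=w$ and $W'(-\phi)=u$. The function $\ln W'$ is $1$-Lipschitz. Integrating $W'$ therefore gives, for $|s|\le1$ of either sign,
\begin{equation}\label{eq:W}
W(z+s)-W(z)\le W'(z)(e^s-1)\le W'(z)(s+s^2).
\end{equation}
We measure progress by the potential
\[
\Phi(M):=\E_P[W(\phi)]+\E_Q[W(-\phi)]+\E_\cD\bigl[\ln(1+e^{\psi(x)})-y\psi(x)\bigr].
\]
Each term is nonnegative, and $\Phi(0,0)\le2+\ln2<3$. Put $\gamma:=1/32$. We describe one random update for each $j\in[2N]$, assuming for now that the functions $V_j$ can be evaluated exactly.

\paragraph*{Location update ($j\le N$).}
Draw real locations $\xi_1,\dots,\xi_{j-1}$. For $z\in\cX\cup\{\bot\}$ let
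\[
a:=V_{j-1}(\xi_1,\dots,\xi_{j-1}),\qquad b(z):=V_j(\xi_1,\dots,\xi_{j-1},z),\qquad \theta(z):=\Theta(a,b(z)).
\]
Replace $\phi$ by $\phi-\gamma\Delta$, where $\Delta(x):=\theta(x)-\theta(\bot)$.

\paragraph*{Label update ($j=N+i$).}
Draw $N$ real records. Retain all locations except the $i$th, and retain the first $i-1$ labels. For $x\in\cX$ and $y\in\bits$, let $b_x(y)$ be the value of $V_j$ when the retained items are completed by making $(x,y)$ the $i$th record. Let
\[
a_x:=g(x)b_x(1)+(1-g(x))b_x(0),\qquad\theta_x(y):=\Theta(a_x,b_x(y)).
\]
Here $a_x$ is the corresponding value of $V_{j-1}$. Replace $\psi(x)$ by $\psi(x)+\gamma w(x)(\theta_x(1)-\theta_x(0))$.

\begin{claim}\label{claim:step}
For every $j\in[2N]$, the expected change in $\Phi$ under the $j$th update is at most $-2\gamma G_j$.
\end{claim}
\begin{proof}
\textbf{Location update.} Fix the prefix. Let $\mu$ and $\nu$ be the laws of a real and an ideal location, as probability measures on $\cX\cup\{\bot\}$, and let $S$ be as in Lemma~\ref{lem:variance}. Since $|\gamma\Delta|\le1$, inequality \eqref{eq:W} bounds the change in $\Phi$ by
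\[
-\gamma\bigl(\E_P[w\Delta]-\E_Q[u\Delta]\bigr)+\gamma^2\bigl(\E_P[w\Delta^2]+\E_Q[u\Delta^2]\bigr).
\]
The function $\theta-\theta(\bot)$ vanishes at $\bot$, so the first bracket equals $2(\E_\mu[\theta]-\E_\nu[\theta])$. For the second bracket, use $\Delta^2\le2\theta^2+2\theta(\bot)^2$ and $\nu(\bot)\ge1/2$. This bounds it by
\[
4\E_\mu[\theta^2\ind_\cX]+4\E_\nu[\theta^2\ind_\cX]+4\theta(\bot)^2\le8S .
\]
By Lemma~\ref{lem:variance}, the change is at most
\[
-2\gamma\E_\mu[\sigma(b)-\sigma(a)]-\gamma S/4+8\gamma^2S=-2\gamma\E_\mu[\sigma(b)-\sigma(a)].
\]
Averaging over the prefix gives $-2\gamma G_j$.

\textbf{Label update.} Fix the retained items and a point $x$. Let $\mu_x$ be the conditional law of $y$ under $\cD$, let $\nu_x:=\bern(g(x))$, and put $\lambda:=\gamma w(x)$. The last integrand in $\Phi$ is $-\ln\nu_x(y)$. The update multiplies $\nu_x(y)$ by $e^{\lambda\theta_x(y)}$ and renormalizes. The change in the conditional expectation of the integrand is thus
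\begin{align*}
\ln\E_{\nu_x}[e^{\lambda\theta_x}]-\lambda\E_{\mu_x}[\theta_x]
&\le-\lambda\bigl(\E_{\mu_x}[\theta_x]-\E_{\nu_x}[\theta_x]\bigr)+\lambda^2\E_{\nu_x}[\theta_x^2]\\
&\le-\gamma w(x)\,\E_{\mu_x}[\sigma(b_x)-\sigma(a_x)],
\end{align*}
by Lemma~\ref{lem:variance} and $\lambda\le1/8$. Now integrate over $P$ and average over the retained items. The $i$th real record is independent of those items. Its location has law $\frac12wP$ on $\cX$, and its label has law $\mu_x$. If its location is $\bot$, then $V_j=V_{j-1}$. The result is therefore $-2\gamma G_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
The algorithm is as follows.
\begin{enumerate}
\item Start from $M_0=(0,0)$, and let $R:=\lceil3N/(\gamma\alpha)\rceil$.
\item For $r=1,\dots,R$, choose $j\in[2N]$ uniformly. Obtain $M_r$ from $M_{r-1}$ by the $j$th update, using fresh samples and the estimates described below.
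\item \textbf{Return} $M_r$ for a uniformly random $r\in\{0,\dots,R-1\}$.
\end{enumerate}

\textbf{Estimating $V_j$.} In each round we store the retained real items and $K$ independent \emph{completions}. A completion consists of the missing locations drawn by the ideal rule, the reference points, the coins of the audit, and a uniform $U_i\in[0,1]$ for each position $i$. A missing label at position $i$ and location $x$ is filled in as $\ind[U_i<g(x)]$. All stored points are annotated once, by the current model. Each value of $V_j$ or $V_{j-1}$ in the update is replaced by the fraction of completions on which the audit rejects.

For each fixed $x$, these estimates have expected absolute error at most $1/\sqrt K$. The function $\Theta$ is Lipschitz on $[0,1]^2$, and the integrands of $\Phi$ are $1$-Lipschitz in $\phi(x)$ and $\psi(x)$. By Fubini's theorem, estimation adds $O(1/\sqrt K)$ to the expected potential. A suitable $K=O(N^2/\alpha^2)$ makes this at most $\gamma\alpha/N$.

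\textbf{Correctness.} Averaging Claim~\ref{claim:step} over $j$ and using \eqref{eq:telescope},
\[
\E[\Phi(M_{r+1})]-\E[\Phi(M_r)]\le-\frac\gamma N\bigl(\E[\rej(M_r)]-3\alpha\bigr).
\]
Sum over $r$, and use $\Phi\ge0$ and $\Phi(M_0)<3$. This gives
\[
\frac1R\sum_{r<R}\E[\rej(M_r)]\le3\alpha+\frac{3N}{\gamma R}\le4\alpha .
\]

\textbf{Complexity.} A round makes at most $N$ draws from $\cD$, since completions make none. Given $M_r(x)$, we compute $M_{r+1}(x)$ by $O(K)$ runs of the audit. These runs need $M_r$ only at $x$ itself, because every other annotation is stored. Evaluating a model therefore takes $O(RK)$ runs. The algorithm samples and annotates $O(RKN)$ points in total.
\end{proof}

When only the labels need to be modeled, no sampler is required.

\begin{lemma}\label{lem:labels}
Let $\cD$ be a probability distribution, and consider an audit of size $N$ and time $t$ that ignores its reference points. With $O(N^2/\alpha)$ samples and time $\poly(N/\alpha)\cdot t$, one can find a model $M=(0,\psi)$ with the following property. If, for every model with $\phi=0$, the audit rejects draws from $\frac12P_g$ with probability at most $\alpha$, then $\E[\rej(M)]\le4\alpha$.
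\end{lemma}
\begin{proof}
Run the algorithm with $Q:=P$, and do nothing in rounds with $j\le N$. The completions for label updates contain no new points, so $P$ need not be sampled for them. Since $\phi=0$, real and ideal locations have the same law, and $\E[\sigma(V_N)]\le2V_0\le2\alpha$. Hence $\sum_{j>N}G_j\ge\rej(M)-2\alpha$, which replaces \eqref{eq:telescope}.
\end{proof}

\subsection{Audits from testers}

Ideal records do not have marginal $Q$, but an audit can pad them until they do. A \emph{weight} is a rule $\kappa$ that computes a number in $[0,1]$ from $(x,y,\phi(x),\psi(x))$. Given a model, we view it as a function $\kappa(x,y)$. Put $\bar\kappa(x):=g(x)\kappa(x,1)+(1-g(x))\kappa(x,0)$, and define the measure
\[
\pi_\kappa:=\kappa w\cD+(1-u\bar\kappa)Q_{1/2}.
\]
Let $Z_\kappa$ be its total mass. For every bounded $f:\cX\to\R$,
\begin{equation}\label{eq:pad}
\E_{\pi_\kappa}[f]-\E_Q[f]=\E_\cD[w\kappa f]-\E_{Q_g}[u\kappa f].
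\end{equation}
In particular, $Z_\kappa-1$ is the right-hand side with $f=1$.

\begin{lemma}\label{lem:pad}
Let $\kappa$ be a weight. Let $\cL$ read $m$ labeled examples and reject with probability at most $\delta$ on every distribution with marginal $Q$. There is a $2\delta$-valid audit $\cA(\kappa,\cL)$ of size $O(\bar m)$ that behaves as follows on real records, for every $\cD$ and $M$.
\begin{enumerate}
\item If $|Z_\kappa-1|>\eps$, it accepts with probability at most $\delta$.
\item Otherwise, it accepts with at most the probability that $\cL$ accepts $\pi_\kappa/Z_\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{trial} uses one record, one reference point $x'$ and a fair coin. On heads, if the record is some $(x,y)\neq\bot$, the trial emits it with probability $\kappa(x,y)$. On tails, it emits $x'$ with a uniform label, with probability $(1-u(x')\bar\kappa(x'))/2$. With a real record, a trial is a draw from $\frac14\pi_\kappa$. With an ideal record, it is a draw from $\frac14(\kappa uQ_g+(1-u\bar\kappa)Q_{1/2})$, whose marginal is exactly $\frac14Q$.

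The audit performs $N:=8m+\lceil32\eps^{-2}\ln(2/\delta)\rceil$ trials, which emit $N'$ examples. It rejects if $|4N'/N-1|>\eps/2$. Otherwise $N'\ge m$, and it returns the verdict of $\cL$ on the first $m$ examples.

By Hoeffding's inequality, $4N'/N$ is within $\eps/2$ of its mean except with probability $\delta$. That mean is $1$ for ideal records and $Z_\kappa$ for real ones. Conditioned on $N'$, the emitted examples are independent draws from the normalized measure. Validity and both claims follow.
\end{proof}

The \emph{conjunction} of several audits runs them on disjoint inputs and accepts if all accept. Sizes and validity errors add.

\begin{definition}[Faithful model]
A model is \emph{faithful for $\kappa$} if
\[
\bigl|\E_\cD[w\kappa f]-\E_{Q_g}[u\kappa f]\bigr|\le2\eps\qquad\text{for all }f\in\cF\cup\{1\}.
\]
\end{definition}

\begin{corollary}\label{cor:faithful}
Let $\cT$ be an $\eps$-identity tester with $m$ samples and time $t$. Fix $O(1)$ weights computable in time $\bar t$. There is an $O(\delta)$-valid audit of size $O(\bar m)$ that rejects, with probability at least $1-\delta$, any model that is not faithful for all of them. With $O(\bar m^2)$ draws from $\cD$ and time $\bar t$, one can find a model that, with probability $1-O(\delta)$, is faithful for all of them and passes a fresh run of the audit.
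\end{corollary}
\begin{proof}
Take the conjunction of the audits $\cA(\kappa,\cT)$, where $\cT$ ignores labels. Suppose $|Z_\kappa-1|\le\eps$ and the marginal of $\pi_\kappa/Z_\kappa$ is within fooling distance $\eps$ of $Q$. Normalization changes $\E_{\pi_\kappa}[f]$ by at most $\eps$, so \eqref{eq:pad} shows that the model is faithful for $\kappa$. Hence Lemma~\ref{lem:pad} and the soundness of $\cT$ give $\rej(M)\ge1-\delta$ for every unfaithful $M$. The last statement follows from Theorem~\ref{thm:repair} and Markov's inequality.
\end{proof}

\section{Equivalence with Testable Learning}\label{sec:tl}

From now on $\cD$ is a probability distribution with marginal $P$.

\subsection{Identity testing implies testable learning}

We regard $1-w(x)$ as the probability of abstaining at $x$. For a model $M$, write
\begin{gather*}
A:=\{x:\phi(x)<0\},\qquad\rho:=\E_P[1-w],\\
\err_w(f):=\E_\cD\bigl[w\,\ind[f(x)\ne y]\bigr],\qquad\err_u(f):=\E_{Q_g}\bigl[u\,\ind[f(x)\ne y]\bigr].
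\end{gather*}
Note that $w=1$ outside $A$ and $u=1$ on $A$. For $B\ge1$, let $d_B(P,Q):=\sup_E\,(P(E)-B\,Q(E))$, where $E$ ranges over events. Thus $d_1=\dtv$, and $d_B(P,Q)=0$ if $P\le BQ$.

\begin{theorem}[Learning with abstention; refinement of Theorem~\ref{thm:main}]\label{thm:abstain}
Let $B\ge1$, and suppose there is an $\eps$-identity tester with $m$ samples and time $t$. With $O(\bar m^2)$ samples from $\cD$ and time $\bar t$, one can find a model and a hypothesis $h$ such that, with probability $1-O(\delta)$,
\begin{gather}
\err_w(h)\le\inf_{f\in\cF}\err_w(f)+6B\eps,\label{eq:opt}\\
\rho\le d_B(P,Q)+2B\eps,\qquad Q(A)\le1/B+2\eps.\label{eq:abstain}
\end{gather}
\end{theorem}
\begin{proof}
Let $h:=\ind[g\ge1/2]$. Apply Corollary~\ref{cor:faithful} to the subprobability measure $\cD/B$ with the weights
\begin{equation}\label{eq:weights}
y,\qquad1-y,\qquad\ind[h(x)\ne y],\qquad\ind_A(x).
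\end{equation}
We show that every faithful model satisfies the conclusions.

We have $\ind[f\ne y]=(1-y)f+y(1-f)$, and $\cF$ is closed under complementation. The first two weights therefore give
\begin{equation}\label{eq:transfer}
|\err_w(f)/B-\err_u(f)|\le4\eps\qquad\text{for all }f\in\cF.
\end{equation}
The third weight, with the constant function $1$, gives $\err_w(h)/B\le\err_u(h)+2\eps$. Under $Q_g$, the hypothesis $h$ predicts the likelier label at every point, so $\err_u(h)\le\err_u(f)$ for every $f$. These inequalities prove \eqref{eq:opt}.

The fourth weight gives $|\E_P[w\ind_A]/B-Q(A)|\le2\eps$. This implies the bound on $Q(A)$, and also
\[
\rho=P(A)-\E_P[w\ind_A]\le P(A)-B\,Q(A)+2B\eps .\qedhere
\]
\end{proof}

Every $h$ satisfies $\err_w(h)\le\err(h,\cD)\le\err_w(h)+\rho$. In particular, if $P\le BQ$, then $\err(h,\cD)\le\opt(\cF,\cD)+8B\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
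Apply Theorem~\ref{thm:abstain} with $B=1$. Estimate $\rho$ to within $\eps$ from $O(\eps^{-2})$ fresh samples. \textbf{Reject} if the estimate exceeds $\eta+3\eps$, and otherwise \textbf{return} $h$. Assume that the conclusions of the theorem hold and that the estimate is accurate.

\textbf{Completeness.} If $\dtv(P,Q)\le\eta$, then $\rho\le\eta+2\eps$, so we do not reject.

\textbf{Soundness.} If we do not reject, then $\rho\le\eta+4\eps$. Hence $\err(h,\cD)\le\err_w(h)+\rho\le\opt(\cF,\cD)+\eta+10\eps$.
\end{proof}

\subsection{Every tester-learner can be made tolerant}

\begin{theorem}[Refinement of Theorem~\ref{thm:intro-repair}]\label{thm:tolerant}
Let $\cL$ read $m$ labeled examples, run in time $t$, and reject with probability at most $\delta$ on every distribution with marginal $Q$. With $O(\bar m^2)$ samples from $\cD$ and time $\bar t$, one can find a model with the following property. Let $\tilde\cD$ be the normalization of $w\cD+(1-u)Q_{1/2}$. With probability $1-O(\delta)$,
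\[
\rho\le\dtv(P,Q)+\eps,\qquad\dtv(\tilde\cD,\cD)\le\rho+\eps,
\]
a draw from $\tilde\cD$ costs $O(1)$ expected draws from $\cD$ and $Q$, and a fresh run of $\cL$ on $\tilde\cD$ does not reject.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:repair} to the conjunction of $\cA(1,\cL)$ and $\cA(\ind_A,\cL_0)$, where $\cL_0$ always accepts. A fresh audit of the resulting model accepts with probability at least $1-16\delta$. By Lemma~\ref{lem:pad}, with probability at least $1-17\delta$, both $Z_1$ and $Z_{\ind_A}$ are within $\eps$ of $1$ and $\cL$ accepts $\tilde\cD=\pi_1/Z_1$.

In that event $\E_P[w\ind_A]\ge Q(A)-\eps$, so $\rho\le P(A)-Q(A)+\eps$. Both $\cD$ and $\tilde\cD$ dominate $w\cD/(1+\eps)$, which has mass at least $1-\rho-\eps$. This bounds their TV distance. Finally, a trial emits a draw from $\tilde\cD$ with probability $Z_1/4\ge1/8$.
\end{proof}

\begin{corollary}\label{cor:semi}
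A $\beta$-semiagnostic $\eps$-testable learner with $m$ samples and time $t$ yields a learner with $O(\bar m^2)$ samples and time $\bar t$ that accepts whenever $\dtv(P,Q)\le\eta$, and whose output has error at most $\beta\cdot\opt(\cF,\cD)+(\beta+1)(\eta+4\eps)+\eps$. Properness is preserved.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:tolerant}, estimate $\rho$ to within $\eps$, and reject if the estimate exceeds $\eta+2\eps$. Otherwise $\dtv(\tilde\cD,\cD)\le\eta+4\eps$. Run the learner on $\tilde\cD$, which takes $O(m)$ trials except with probability $\delta$. Passing from $\tilde\cD$ to $\cD$ changes both $\err(h,\cdot)$ and $\opt(\cF,\cdot)$ by at most $\eta+4\eps$.
\end{proof}

Origin-centered halfspaces have an $O(1)$-semiagnostic $\eps$-testable learner with respect to the standard Gaussian that runs in time $\poly(n/\eps)$ \cite{DKKLZ23}. Corollary~\ref{cor:semi} gives the tolerant version stated in the introduction.

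\begin{remark}[The quadratic overhead is necessary]\label{rem:tight}
Take the setting of Example~\ref{ex:collision}, with $m=O(\sqrt k)$ and $\eps$ a small constant. A learner that sees at most $k/2$ examples of a uniformly random function has expected error at least $1/4$, while $\opt=0$. So Theorem~\ref{thm:main} needs $\Omega(m^2)$ samples.

If Theorem~\ref{thm:tolerant} is applied to the same tester, the marginal of $\tilde\cD$ is $\eps$-close to $Q$ in TV distance, and hence $|\rho-\dtv(P,Q)|\le2\eps$. Estimating the distance to uniformity within a small constant takes $\Omega(k/\log k)$ samples \cite{VV11}. So that theorem is optimal up to a factor of $\log m$, even without labels.
\end{remark}

\subsection{Testable query learning implies identity testing}

We answer queries from a table of randomly labeled points. This device comes from \cite{Fel09,LQ26}.

\begin{theorem}\label{thm:queries}
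Suppose $\cL$ is an $(\eps/8)$-testable query learner with $m$ samples, $q$ queries and time $t$. Let $N:=C(m^2+(m+q)/\eps+\eps^{-2})$ for a large constant $C$, and suppose $Q$ is $(\delta/N^2)$-diffuse. Then there is an $\eps$-identity tester with $N$ samples and time $\poly(N)\cdot(t+t_Q)$.
\end{theorem}
\begin{proof}
The tester works as follows.
\begin{enumerate}
\item Draw a table $(x_i,y_i)_{i\le N}$ from $\mathrm{Mix}(P,Q)$. \textbf{Reject} if two of its points share a cell.
\item Define $\ell:\cX\to\bits$ to be $y_i$ on the cell of $x_i$, and a lazily sampled uniform bit on each other cell. Run $\cL$ with labeling function $\ell$ and marginal $\Unif(\{x_1,\dots,x_N\})$.
\item \textbf{Reject} if $\cL$ rejects or if its hypothesis has error below $\frac12-\frac\eps8$ on the table. Otherwise \textbf{accept}.
\end{enumerate}

\textbf{Completeness.} Let $P=Q$. Two points share a cell with probability at most $\delta$. Outside this event, the experiment agrees with one in which $\ell$ is a uniformly random labeling of the cells, the $x_i\sim Q$ are independent of $\ell$, and $y_i=\ell(x_i)$.

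In that experiment, $\cL$ samples some index twice with probability at most $m^2/N\le\delta$. Conditioned on distinct indices, its samples are independent draws from $Q$, independent of $\ell$. So it rejects with probability $O(\delta)$. It reads the labels of at most $m+q$ cells, and the other labels remain uniform given the points and its view. By Hoeffding's inequality, its error on the table is at least $\frac12-\frac{m+q}N-O(N^{-1/2})\ge\frac12-\frac\eps8$, except with probability $O(\delta)$.

\textbf{Soundness.} Let $\dist_\cF(P,Q)>\eps$. By \eqref{eq:mix} and Hoeffding's inequality, some $f\in\cF$ has error below $\frac12-\frac\eps4$ on the table, except with probability $\delta$. The learner is sound for every marginal, including the uniform distribution on the table. So, except with probability $\delta$, it rejects or returns a hypothesis with error below $\frac12-\frac\eps8$.
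\end{proof}

\subsection{Implications for testable proper learning}

A faithful model replaces the data by an explicit learning problem over $Q$, in which queries cost no samples.

\begin{theorem}\label{thm:proper}
Suppose there is an $\eps$-identity tester with $m$ samples and time $t$. Let $\cL$ be a proper agnostic learner for $\cF$ under $Q$ with excess error $\eps$, time $t_\cL$, and $q\ge1$ samples or queries. If $\cL$ makes queries, assume that $\cF$ has VC dimension $d$ and that $Q$ is $\tau$-diffuse for $\tau=c\eps^2/(d\log(2/\eps))$, where $c$ is a small constant. Then for every $\eta$ there is an $\eta$-tolerant $O(\eps)$-testable proper learner with $O(\bar m^2)$ samples, no queries, and time $t_\cL+\poly(q)\cdot\bar t$.
\end{theorem}
\begin{proof}
Run the learner of Theorem~\ref{thm:main}, and reject if it does. Put $g':=ug+(1-u)/2$. Then $\err(f,Q_{g'})=\err_u(f)+\frac12\E_Q[1-u]$ for every $f$. Suppose $\hat f\in\cF$ has excess error $O(\eps)$ on $Q_{g'}$. By \eqref{eq:transfer}, it minimizes $\err_w$ over $\cF$ to within $O(\eps)$, so
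\begin{equation}\label{eq:proper}
\err(\hat f,\cD)\le\opt(\cF,\cD)+\rho+O(\eps).
\end{equation}
Since $\rho\le\eta+4\eps$, it remains to find such an $\hat f$. If $\cL$ uses only samples, run it on $Q_{g'}$.

Otherwise, give each cell $J$ an independent, lazily sampled uniform threshold $U_J\in[0,1]$. Run $\cL$ on the function $\ell(x):=\ind[U_J<g'(x)]$, where $J$ is the cell of $x$. For fixed $f$, the quantity $\err(f,Q_\ell)$ is a sum over cells of independent terms in $[0,Q(J)]$, and its mean is $\err(f,Q_{g'})$. It deviates from the mean by more than $\eps$ with probability at most $2e^{-2\eps^2/\tau}$.

The class $\cF$ has an $\eps$-net in $L_1(Q)$ of size $(2/\eps)^{O(d)}$ \cite{Hau95}. By a union bound over the net, with probability $1-\delta$ the deviation is at most $3\eps$ for all $f\in\cF$. The output of $\cL$ then has excess error at most $7\eps$ on $Q_{g'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-proper}]
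We use the same ingredients as \cite{BDF26}. Halfspaces and size-$s$ decision trees have testable learners with times $n^{\tilde O(1/\eps^2)}$ and $n^{O(\log(s/\eps))}$, respectively \cite{GKK23,KSV24,GSSV24}. By \cite{BDF26}, they have identity testers with the same bounds.

Halfspaces have a proper agnostic learner under the Gaussian with $\poly(n/\eps)$ queries and time $\poly(n/\eps)+(1/\eps)^{O(1/\eps^6)}$ \cite[Theorem~A.1]{DKKTZ24}. The Gaussian is $\tau$-diffuse for every $\tau$, with cells indexed by $\lfloor x_1/\tau\rfloor$. So Theorem~\ref{thm:proper} applies.

Decision trees have a proper agnostic query learner under the uniform distribution with time $\poly(n)\cdot(s/\eps)^{O(\log((\log s)/\eps))}$ \cite{BLQT22}. Their VC dimension is $O(s\log(ns))$. If $2^{-n}\le\tau$, apply Theorem~\ref{thm:proper}. Otherwise $2^n\le\poly(ns/\eps)$, and dynamic programming over the $3^n$ subcubes finds the best size-$s$ tree for $Q_{g'}$. Then \eqref{eq:proper} applies.
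\end{proof}

\subsection{Families of marginals and refutation}

Let $\cQ$ be any family of distributions on $\cX$. A testable learner with respect to $\cQ$ must not reject when $P\in\cQ$.

\begin{definition}
An \emph{$\eps$-refuter} for $(\cQ,\cF)$ accepts $Q_{1/2}$ for every $Q\in\cQ$, and rejects every $\cD$ with $\opt(\cF,\cD)<\frac12-\eps$, each with probability at least $1-\delta$.
\end{definition}

An $(\eps/2)$-testable learner gives an $\eps$-refuter: reject if the learner rejects, or if its hypothesis has error below $\frac12-\frac\eps4$ on $O(\eps^{-2})$ fresh examples. The converse is as follows.

\begin{theorem}\label{thm:refutation}
An $\eps$-refuter with $m$ samples and time $t$ yields a $3\eps$-testable learner with respect to $\cQ$ with $O(\bar m^2)$ samples and time $\poly(\bar m)\cdot t$.
\end{theorem}
\begin{proof}
Let $h:=\ind[g\ge1/2]$, and write $f^\pm:=2f-1$. Consider the following audit, whose size $N$ is a large constant times $\bar m$.
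\begin{enumerate}
\item Discard the records equal to $\bot$. \textbf{Reject} if fewer than $N/4$ remain.
\item Relabel $m$ of them by $y'\sim\bern\bigl(\frac{1+y-g(x)}2\bigr)$. \textbf{Reject} if the refuter rejects these examples.
\item \textbf{Reject} if the average of $(y-g(x))h^\pm(x)$ over the others is below $-\eps/2$.
\end{enumerate}
The learner finds a model by Lemma~\ref{lem:labels}, with $\alpha=O(\delta)$, and audits it on fresh real records. It returns $h$ if the audit accepts, and rejects otherwise.

\textbf{Completeness.} Let $P\in\cQ$. Under $P_g$, the label $y'$ is uniform and independent of $x$, and $(y-g)h^\pm$ has mean zero. So the hypothesis of Lemma~\ref{lem:labels} holds, and the fresh audit rejects with probability $O(\delta)$.

\textbf{Soundness.} The error of $f$ on the relabeled distribution is $\frac12-\frac12\E_\cD[(y-g)f^\pm]$. Hence, except with probability $O(\delta)$, the audit accepts only if $\E_\cD[(y-g)f^\pm]\le2\eps$ for all $f\in\cF$ and $\E_\cD[(y-g)h^\pm]\ge-\eps$. Every Boolean function $f$ satisfies
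\[
\err(f,\cD)=\tfrac12-\E_P\bigl[(g-\tfrac12)f^\pm\bigr]-\E_\cD\bigl[(y-g)f^\pm\bigr].
\]
Since $h$ maximizes the first expectation, $\err(h,\cD)\le\opt(\cF,\cD)+3\eps$.
\end{proof}

The reduction never changes the marginal. So if the refuter is sound only for certain marginals, as in \cite{KL18}, the learner is sound for those marginals.

\section{Applications to PAC Verification}\label{sec:ver}

Finding a faithful model takes $O(\bar m^2)$ samples, but checking one takes only $O(\bar m)$. We give the first job to the prover.

\begin{proof}[Proof of Theorem~\ref{thm:verification}]
Use Corollary~\ref{cor:faithful} with the weights \eqref{eq:weights}. The protocol is as follows.
\begin{enumerate}
\item The prover finds a model from its own samples and sends a deterministic program for it. The verifier enforces the time bound and the bound on $|\phi|,|\psi|$ of an honest program, so that every message defines a model.
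\item The verifier runs the audit on its own samples, and estimates $\rho$ to within $\eps$.
\item The verifier \textbf{rejects} if the audit rejects or the estimate exceeds $3\eps$. Otherwise it \textbf{returns} $h=\ind[g\ge1/2]$.
\end{enumerate}
The sample and time bounds follow from Corollary~\ref{cor:faithful}.

\textbf{Completeness.} With probability $1-O(\delta)$, the honest model is faithful and passes the audit. If $P=Q$, then $\rho\le2\eps$ by \eqref{eq:abstain}, and an accurate estimate is at most $3\eps$.

\textbf{Soundness.} The message is independent of the verifier's samples. An unfaithful model is rejected with probability at least $1-\delta$. A faithful model satisfies \eqref{eq:opt} with $B=1$, and an accurate estimate lets it through only if $\rho\le4\eps$. In that case $\err(h,\cD)\le\opt(\cF,\cD)+10\eps$.

For a proper protocol, the verifier instead returns a member of $\cF$ with excess error at most $\eps$ on $Q_{g'}$. This takes no samples from $\cD$, and it is sound by \eqref{eq:proper}.

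\textbf{The converse.} This combines two reductions of \cite{BDF26}. Simulate the honest prover on $Q_{1/2}$ and the verifier on $\mathrm{Mix}(P,Q)$. Reject if the verifier rejects, or if its output has error below $\frac12-\frac\eps4$ on $O(\eps^{-2})$ fresh examples. If $P=Q$, the protocol is complete and every hypothesis has error $\frac12$. If $\dist_\cF(P,Q)>\eps$, then by \eqref{eq:mix} and soundness, any output has error below $\frac12-\frac{3\eps}8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivalence}]
A tester gives a tolerant learner by Theorem~\ref{thm:main}, and $\eta=0$ gives a testable learner. A testable learner is a protocol with a silent prover. A protocol gives a tester by Theorem~\ref{thm:verification}. Finally, a testable learner is also a query learner, and a query learner gives a tester by Theorem~\ref{thm:queries}.
\end{proof}

\section{Learning from Shifted or Contaminated Data via Identity Testing}\label{sec:shift}

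In this section we assume an $\eps$-identity tester to $Q$ against $\cF$ with $m$ samples and time $t$.

\subsection{Distribution shift}

\begin{theorem}\label{thm:shift}
Let $B\ge1$. Let $\cD_{\rm train}$ have marginal $Q$, and let $\cD_{\rm test}$ have an arbitrary marginal $P$. From $O(\bar m^2)$ labeled training samples and unlabeled test samples, one can find in time $\bar t$ a hypothesis $h$ and a model with the following property. With probability $1-O(\delta)$, the bounds \eqref{eq:abstain} hold and, for all $f\in\cF$,
\[
\E_{\cD_{\rm test}}\bigl[w\,\ind[h(x)\ne y]\bigr]\le\err(f,\cD_{\rm test})+B\bigl(\err(f,\cD_{\rm train})+\opt(\cF,\cD_{\rm train})+14\eps\bigr).
\]
\end{theorem}
\begin{proof}
Theorem~\ref{thm:main} gives $h$ with $\err(h,\cD_{\rm train})\le\opt(\cF,\cD_{\rm train})+10\eps$. Attach the label $0$ to every test point, and apply Corollary~\ref{cor:faithful} to $P/B$ with the weights $h(x)$, $1-h(x)$ and $\ind_A(x)$. The last weight gives \eqref{eq:abstain} as before. Since $\ind[f\ne h]=(1-h)f+h(1-f)$, the first two give
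\[
\tfrac1B\E_P\bigl[w\,\ind[f\ne h]\bigr]\le Q(f\ne h)+4\eps\le\err(f,\cD_{\rm train})+\err(h,\cD_{\rm train})+4\eps .
\]
To finish, use $\ind[h\ne y]\le\ind[f\ne y]+\ind[f\ne h]$.
\end{proof}

For tolerant TDS learning, take $B=1$ and reject when an estimate of $\rho$ exceeds $\eta+3\eps$. Every test marginal within TV distance $\eta$ of $Q$ is accepted. Upon acceptance, the test error is at most
\[
\inf_{f\in\cF}\bigl(\err(f,\cD_{\rm train})+\err(f,\cD_{\rm test})\bigr)+\opt(\cF,\cD_{\rm train})+\eta+O(\eps).
\]
For PQ learning, where one $f\in\cF$ labels both distributions, take $B=\eps^{-1/2}$ and abstain on $A$. The abstention rate under $Q$ is at most $3\sqrt\eps$. The probability of a wrong prediction under $P$ is at most $14\sqrt\eps$.

\subsection{Nasty noise}

In this model, a sample $S^*$ of size $N$ is drawn from a distribution $\cD^*$ with marginal $Q$. An adversary inspects it and replaces at most $\eta N$ examples, and the learner receives the result $S$. We handle the adversary's adaptivity by subsampling, an idea from \cite{BLMT22}.

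\begin{theorem}\label{thm:nasty}
Let $\cX$ be finite, and let $N\ge C\bar m^2\log(2|\cX|)/\eps$ for a large constant $C$. Given random access to $S$, one can find in time $\bar t$ a hypothesis $h$ that satisfies, with probability $1-O(\delta)$,
\[
\err(h,\cD^*)\le\opt(\cF,\cD^*)+2\eta+O(\sqrt\eps).
\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:abstain} to $\cD:=\Unif(S)$ with $B:=\eps^{-1/2}$. Choose $f\in\cF$ with excess error at most $\eps$ on $\cD^*$.

Fix all randomness of the algorithm except the answers to its $O(\bar m^2)$ draws from $\cD$. This randomness is independent of $S^*$, and it leaves $(2|\cX|)^{O(\bar m^2)}$ possibilities for the pair $(A,h)$. Apply Hoeffding's inequality and a union bound over them. With probability $1-\delta$, the frequency of $A$ and the errors of $h$ and $f$ on $S^*$ are within $\sqrt\eps$ of their values under $\cD^*$.

An example of $S^*$ that $h$ misclassifies was replaced, or lies in $A$, or is an example of $S$ with $w=1$. By \eqref{eq:opt} and \eqref{eq:abstain},
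\[
\err(h,\Unif(S^*))\le\eta+\bigl(Q(A)+\sqrt\eps\bigr)+\err_w(h)\le\eta+\err_w(f)+O(\sqrt\eps).
\]
Finally, $\err_w(f)\le\err(f,\Unif(S))\le\err(f,\Unif(S^*))+\eta$.
\end{proof}

\begin{thebibliography}{GHKRW23}
\small

\bibitem[BDF26]{BDF26} M.~Bun, R.~Desai, and R.~Ferreira Pinto Jr. Testing distributions against bounded distinguishers. arXiv:2607.15645, 2026.

\bibitem[BEK02]{BEK02} N.~Bshouty, N.~Eiron, and E.~Kushilevitz. PAC learning with nasty noise. \emph{Theoret. Comput. Sci.}, 288(2), 2002.

\bibitem[BLMT22]{BLMT22} G.~Blanc, J.~Lange, A.~Malik, and L.-Y. Tan. On the power of adaptivity in statistical adversaries. In \emph{COLT}, 2022.

\bibitem[BLQT22]{BLQT22} G.~Blanc, J.~Lange, M.~Qiao, and L.-Y. Tan. Properly learning decision trees in almost polynomial time. \emph{J. ACM}, 69(6), 2022.

\bibitem[CFHS26]{CFHS26} X.~Chen, R.~Ferreira Pinto Jr., N.~Harms, and R.~Servedio. Testable testing: Distribution-robust property testing. arXiv:2611.27033, 2026.

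\bibitem[CGKSV26]{CGKSV26} G.~Chandrasekaran, G.~Gkrinias, A.~Klivans, K.~Stavropoulos, and A.~Vasilyan. Iterative Chow filtering for learning with distribution shift. Preprint, 2026.

\bibitem[CGR18]{CGR18} C.~Canonne, T.~Gouleakis, and R.~Rubinfeld. Sampling correctors. \emph{SIAM J. Comput.}, 47(4), 2018.

\bibitem[CKKSV24]{CKKSV24} G.~Chandrasekaran, A.~Klivans, V.~Kontonis, K.~Stavropoulos, and A.~Vasilyan. Efficient discrepancy testing for learning with distribution shift. In \emph{NeurIPS}, 2024.

\bibitem[DKKLZ23]{DKKLZ23} I.~Diakonikolas, D.~Kane, V.~Kontonis, S.~Liu, and N.~Zarifis. Efficient testable learning of halfspaces with adversarial label noise. In \emph{NeurIPS}, 2023.

\bibitem[DKKTZ24]{DKKTZ24} I.~Diakonikolas, D.~Kane, V.~Kontonis, C.~Tzamos, and N.~Zarifis. Agnostically learning multi-index models with queries. In \emph{FOCS}, 2024.

\bibitem[DKRRY21]{DKRRY21} C.~Dwork, M.~Kim, O.~Reingold, G.~Rothblum, and G.~Yona. Outcome indistinguishability. In \emph{STOC}, 2021.

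\bibitem[Fel09]{Fel09} V.~Feldman. On the power of membership queries in agnostic learning. \emph{J. Mach. Learn. Res.}, 10, 2009.

\bibitem[GHKRW23]{GHKRW23} P.~Gopalan, L.~Hu, M.~Kim, O.~Reingold, and U.~Wieder. Loss minimization through the lens of outcome indistinguishability. In \emph{ITCS}, 2023.

\bibitem[GKK23]{GKK23} A.~Gollakota, A.~Klivans, and P.~Kothari. A moment-matching approach to testable learning and a new characterization of Rademacher complexity. In \emph{STOC}, 2023.

\bibitem[GKKM20]{GKKM20} S.~Goldwasser, A.~Kalai, Y.~Kalai, and O.~Montasser. Beyond perturbations: Learning guarantees with arbitrary adversarial test examples. In \emph{NeurIPS}, 2020.

\bibitem[GRSW22]{GRSW22} P.~Gopalan, O.~Reingold, V.~Sharan, and U.~Wieder. Multicalibrated partitions for importance weights. In \emph{ALT}, 2022.

\bibitem[GRSY21]{GRSY21} S.~Goldwasser, G.~Rothblum, J.~Shafer, and A.~Yehudayoff. Interactive proofs for verifying machine learning. In \emph{ITCS}, 2021.

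\bibitem[GSSV24]{GSSV24} S.~Goel, A.~Shetty, K.~Stavropoulos, and A.~Vasilyan. Tolerant algorithms for learning with arbitrary covariate shift. In \emph{NeurIPS}, 2024.

\bibitem[Hau95]{Hau95} D.~Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}, 69(2), 1995.

\bibitem[HKRR18]{HKRR18} U.~H\'ebert-Johnson, M.~Kim, O.~Reingold, and G.~Rothblum. Multicalibration: Calibration for the (computationally-identifiable) masses. In \emph{ICML}, 2018.

\bibitem[KK21]{KK21} A.~Kalai and V.~Kanade. Efficient learning with arbitrary covariate shift. In \emph{ALT}, 2021.

\bibitem[KL18]{KL18} P.~Kothari and R.~Livni. Improper learning by refuting. In \emph{ITCS}, 2018.

\bibitem[KPSV26]{KPSV26} A.~Klivans, S.~Patel, K.~Stavropoulos, and A.~Vasilyan. Equivalence of coarse and fine-grained models for learning with distribution shift. Preprint, 2026.

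\bibitem[KSTV25]{KSTV25} A.~Klivans, K.~Stavropoulos, K.~Tian, and A.~Vasilyan. The power of iterative filtering for supervised learning with (heavy) contamination. In \emph{NeurIPS}, 2025.

\bibitem[KSV24]{KSV24} A.~Klivans, K.~Stavropoulos, and A.~Vasilyan. Testable learning with distribution shift. In \emph{COLT}, 2024.

\bibitem[KSV26]{KSV26} A.~Klivans, K.~Stavropoulos, and A.~Vasilyan. Sandwiching polynomials for geometric concepts with low intrinsic dimension. arXiv:2602.24178, 2026.

\bibitem[LQ26]{LQ26} J.~Lange and M.~Qiao. Limitations of membership queries in testable learning. In \emph{ITCS}, 2026.

\bibitem[MPV25]{MPV25} C.~Marcussen, A.~Putterman, and S.~Vadhan. Characterizing the distinguishability of product distributions through multicalibration. In \emph{CCC}, 2025.

\bibitem[Pan08]{Pan08} L.~Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inf. Theory}, 54(10), 2008.

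\bibitem[RV23]{RV23} R.~Rubinfeld and A.~Vasilyan. Testing distributional assumptions of learning algorithms. In \emph{STOC}, 2023.

\bibitem[TTV09]{TTV09} L.~Trevisan, M.~Tulsiani, and S.~Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. In \emph{CCC}, 2009.

\bibitem[Vad17]{Vad17} S.~Vadhan. On learning vs.\ refutation. In \emph{COLT}, 2017.

\bibitem[VV11]{VV11} G.~Valiant and P.~Valiant. The power of linear estimators. In \emph{FOCS}, 2011.

\bibitem[VZ13]{VZ13} S.~Vadhan and C.~J. Zheng. A uniform min-max theorem with applications in cryptography. In \emph{CRYPTO}, 2013.

\bibitem[Yao82]{Yao82} A.~Yao. Theory and applications of trapdoor functions. In \emph{FOCS}, 1982.

\end{thebibliography}

\end{document}
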